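\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[arrow, matrix]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sh}{\mathrm{Sh}}
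\newcommand{\DM}{\mathrm{DM}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\ch}{char}

\title[Base change at the residue characteristic]{Base change for higher zero-cycles at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper scheme over a henselian discrete valuation ring, with generic fibre of dimension $d$. We show that in weights at least $d$, and in all degrees, the motivic cohomology of $X$ modulo $n$ is pro-isomorphic to that of the thickenings of the special fibre. The integer $n$ only has to be invertible on the generic fibre, so in mixed characteristic it is arbitrary. For smooth $X$ in mixed characteristic we deduce that a higher zero-cycle on the special fibre, with integral or finite coefficients, lifts to $X$ if and only if its \'etale class does. We also deduce the $p$-adic conjecture of Kerz, Esnault and Wittenberg, in the Nisnevich topology.
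\end{abstract}

\maketitle

\section{Introduction}
Let $\O_K$ be a henselian discrete valuation ring with quotient field $K$, local parameter $\pi$ and residue field $k$. Let $X$ be a proper $\O_K$-scheme whose generic fibre $X_K$ has dimension $d$. We put $X_m=X\otimes\O_K/\pi^{m+1}$, so that $X_0$ is the special fibre, and $\Lambda=\Z/n\Z$.

Suppose for the moment that $X$ is smooth and projective, that $\O_K$ is excellent and that $n$ is invertible in $k$. The restriction map $CH^d(X)/n\to CH^d(X_0)/n$ is then bijective. This is due to Saito and Sato \cite{SS} for finite or separably closed $k$, and to Kerz, Esnault and Wittenberg \cite{KEW} for perfect $k$, who build on an idea of Bloch \cite[App.]{EW}. Singular special fibres are treated in \cite{KEW} and \cite{BiK}. For higher Chow groups, L\"uders proved in \cite{Lu1} that
\begin{equation}\label{res}
res:CH^d(X,1;\Lambda)\to CH^d(X_0,1;\Lambda)
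\end{equation}
is surjective, and injective if $d=2$. In \cite{Lu2} he proved a restriction isomorphism for the groups $CH^{d+j}(X,j;\Lambda)$.

If the residue characteristic divides $n$, then (\ref{res}) need not be injective or surjective (see remark \ref{sharp}), and the thickenings $X_m$ have to be taken into account. Section 10 of \cite{KEW} makes a prediction for each of the two situations. We state the second one for smooth schemes, as in \cite[Sec. 7]{HL}.

\begin{conj}\label{conj} Let $X$ be flat and projective over $\O_K$.
\begin{enumerate}
\item If $X$ is regular and $n$ is invertible in $k$, then $H^i(X,\Lambda(d))\to H^i_{\cdh}(X_0,\Lambda(d))$ is bijective for all $i$.
\item If $X$ is smooth, $\ch K=0$ and $k$ is perfect of characteristic $p>0$, then
$$CH^d(X)/p^r\to\{H^d(X_m,\mathcal K^M_d/p^r)\}_m$$
is an isomorphism of pro-abelian groups.
\end{enumerate}
\end{conj}

For the surjectivity in (2) see \cite{Lu3}, for the case $d\leq 2$ see \cite[Sec. 7]{HL}, and for the relation to the $p$-adic cycle class map see \cite[Sec. 5]{Lu4}.

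In this article we remove the assumption that $n$ is invertible in $k$, in all degrees at once. We write $\Lambda(q)$ for the motivic complexes of Elmanto--Morrow \cite{EM} and Bouis \cite{Bo}. On a smooth scheme $S$ over a field or a discrete valuation ring they give $H^{2q-a}(S,\Lambda(q))=CH^q(S,a;\Lambda)$ \cite[Thm. A]{BoK}. We write $R\Gamma_{\et}(S,\Lambda(q))$ for the syntomic cohomology of Bhatt--Lurie \cite[Sec. 8.4]{BL}, taken separately for each prime power in $n$. It is $R\Gamma_{\et}(S,\mu_n^{\otimes q})$ if $n$ is invertible on $S$, and it is \'etale motivic cohomology if $S$ is smooth as above. Our main result is the following:

\begin{theorem}\label{mt}
Let $X$ be proper over $\O_K$, let $q\geq d$ and let $n$ be invertible in $K$.
\begin{enumerate}
\item The following square is homotopy cartesian:
$$\xymatrix{
R\Gamma(X,\Lambda(q))\ar[r]\ar[d] & R\Gamma_{\et}(X,\Lambda(q))\ar[d]\\
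R\Gamma(X_0,\Lambda(q))\ar[r] & R\Gamma_{\et}(X_0,\Lambda(q)).}$$
\item For every $i$ the restriction map
$$H^i(X,\Lambda(q))\to\{H^i(X_m,\Lambda(q))\}_m$$
is an isomorphism of pro-abelian groups.
\end{enumerate}
\end{theorem}

If $n$ is invertible in $k$, then the system in (2) is constant and $\Lambda(q)$ is the usual cdh-motivic complex \cite{BEM}. The theorem then specialises to conjecture \ref{conj}(1), so it contains the results of \cite{Lu1}. Our main interest is in the primes that are not invertible in $k$. Having all primes available leads to an integral statement.

\begin{corollary}\label{integral}
Let $\ch K=0$, let $X$ be smooth and proper over $\O_K$ and let $q\geq d$. There is a long exact sequence
\begin{multline*}
\cdots\to CH^q(X,a)\to CH^q(X_0,a)\oplus H^{2q-a}_{\et}(X,\Z(q))\\
\to H^{2q-a}_{\et}(X_0,\Z(q))\to CH^q(X,a-1)\to\cdots,
\end{multline*}
and likewise with coefficients in $\Z/n\Z$ for every $n$. In particular an element of $CH^q(X_0,a)$ lifts to $X$ if and only if its \'etale class does.
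\end{corollary}

\begin{corollary}\label{milnor}
Conjecture \ref{conj}(2) holds, with $\mathcal K^M_d$ the improved Milnor K-sheaf in the Nisnevich topology. The field $k$ need not be perfect.
\end{corollary}

The bound $q\geq d$ is optimal. The case we do not settle is the one where $K$ itself has characteristic $p$ and $p$ divides $n$. Both points are discussed in section \ref{remarks}, together with applications to the cycle class map and to torsion in $CH_0(X_K)$.

The proof compares $X_K$ with its analytification, which we describe by means of valuation rings as in \cite{BM} and \cite{EHIK}. The model for this is Ayoub's theory of rigid analytic motives \cite{Ay} (see also \cite{Sc}). That theory contracts the unit disc, whereas cohomology modulo $p$ is not invariant under the unit disc. We work instead with discs of growing radii, as Kerz, Saito and Tamme do for K-theory \cite{KST}. We show that analytified motives modulo $n$ are homotopy invariant in this weaker sense and satisfy a cancellation property. Both statements are reduced to curves, where the input is a local-global principle for the Brauer group of the kind proved in \cite{HHK} and \cite{Me}. Duality then gives the comparison in all dimensions.

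\section{Main result}\label{mainresult}
Until the proof of theorem \ref{mt} at the end of this section, $V$ is a henselian valuation ring of rank one with perfect quotient field $K$. We fix a non-zero non-unit $\pi\in V$ and assume that $n$ is invertible in $K$. Schemes are quasi-compact and quasi-separated, and derived categories are understood as $\infty$-categories. By $S^{\pf}$ we mean the perfection of $S$ if $\ch K>0$, and $S$ itself otherwise.

A \emph{test ring} is a henselian valuation ring $W$ of finite rank over $V$ with $W=W^{\pf}$. Localisations of test rings and their quotients by prime ideals are test rings. We call $W$ \emph{analytic} if $\pi$ is neither zero nor a unit in $W$, and we put $W_K=W[1/\pi]$. An analytic test ring of rank one satisfies the same assumptions as $V$, so everything proved for $V$ applies to it.

For a test ring $B$, let $\Sh(B)$ be the category of cdh sheaves $G$ on $B$-schemes with values in $D(\Lambda)$ which are finitary (compatible with filtered colimits of rings) and satisfy $G(S)=G(S^{\pf})$. If $G$ is any finitary cdh sheaf, then so is $S\mapsto G(S^{\pf})$. Hence $\Sh(B)$ is a symmetric monoidal localisation of the category of finitary presheaves. We write $G(S)$ or $R\Gamma(S,G)$ for sections, $\Lambda[S]$ for the sheaf generated by a finitely presented scheme $S$, and $G^S$ for $G(-\times S)$. We use the following facts from \cite[Sec. 2, in particular Thm. 2.4.15]{EHIK}.
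\begin{itemize}
\item[(S1)] Sheaves are nil-invariant and their colimits are computed on sections. The evaluations at test rings are symmetric monoidal, are unchanged by sheafification and jointly detect isomorphisms.
\item[(S2)] For finitely presented $S$ there is a convergent spectral sequence
$$H^a_{\cdh}(S,\cH^bG)\Rightarrow H^{a+b}(S,G),\qquad 0\leq a\leq \dim_vS,$$
and the stalks of $\cH^bG$ are the groups $H^b(W,G)$. The valuative dimension $\dim_vS$ is finite. It is at most $2$ if $S$ is flat over $V$ and $\dim S_K=1$.
\end{itemize}
In particular, a composite of $\dim_vS+1$ maps which are zero on $E_2$-terms is zero on $H^*(S,-)$.

Let $\DM$ be Voevodsky's category of unbounded effective motives over $K$ with coefficients in $\Lambda$ \cite{MVW}. A test ring over $K$ is a filtered union of smooth $K$-subalgebras, by the local uniformisation theorems of Zariski and Temkin \cite{Te} (see \cite[Sec. 4.1]{AD}). Therefore a presheaf on smooth $K$-schemes has a value on each such test ring, and it generates an object of $\Sh(K)$ with the same values. By (S1), every object of $\Sh(K)$ is generated in this way by its restriction to smooth schemes.

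By the cancellation theorem \cite{Vo1}, an object $F\in\DM$ is represented on smooth schemes by a module over the motivic Eilenberg--MacLane spectrum $H\Lambda$. The cohomology theory which this module defines on all $K$-schemes lies in $\Sh(K)$ (see \cite{Ci}, \cite{EHIK}, \cite{EK}), so it is the sheaf generated by $F$. We denote it again by $F$ and call such sheaves \emph{motives}. Restriction to a perfect extension of $K$ corresponds to base change of motives.

Put $E(q)=R\Gamma_{\et}(-,\mu_n^{\otimes q})$ and let $Q(q)$ be the cdh sheafification of $\tau^{>q}E(q)$. The Beilinson--Lichtenbaum theorem \cite{Vo2} gives a triangle of motives
\begin{equation}\label{BLtriangle}
\Lambda(q)\to E(q)\to Q(q).
\end{equation}

For $F\in\Sh(K)$ define $j_*F\in\Sh(V)$ by $j_*F(S)=F(S_K)$. Let $j_!F$ be the sheafification of the presheaf which is $F(S)$ if $\pi$ is invertible on $S$ and zero otherwise. The \emph{analytification} $F^\sharp$ is defined by the triangle
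$$j_!F\to j_*F\to F^\sharp.$$
We have $F^\sharp(W)=F(W_K)$ for analytic test rings, and $F^\sharp(W)=0$ for all other test rings. The three functors preserve colimits. By (S1) they are compatible with replacing $V$ by an analytic test ring of rank one.

If $F$ lies in degrees $\geq b$, then so do the three sheaves. For finitely presented $X$ it follows that
\begin{equation}\label{lowest}
H^b(X,j_!F)=\ker\Big[H^b(X_K,F)\to\prod_{W}H^b(W_K,F)\Big],
\end{equation}
where $W$ runs through the analytic test rings over $X$.

We begin with three lemmas.

\begin{lemma}\label{etale}
Let $A$ be a bounded complex of \'etale sheaves of $\Lambda$-modules on $\Spec K$ and let $E=R\Gamma_{\et}(-,A)$. Then $R\Gamma(X,j_!E)=0$ for $X$ proper over $V$. Moreover $E^\sharp(\A^1_V)=R\Gamma_{\et}(V[t]^h[1/\pi],A)$, where $h$ denotes henselisation along $\pi$.
\end{lemma}
\begin{proof}
\'Etale cohomology with coefficients in the extension by zero of $A$ to $\Spec V$ is an object of $\Sh(V)$. The natural map from $j_!E$ to it is an isomorphism on test rings. The two assertions now follow from the proper base change theorem and from its affine analogue \cite{Ga}.
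\end{proof}

Together with (\ref{BLtriangle}) this gives, for proper $X$,
\begin{equation}\label{shift}
R\Gamma(X,j_!\Lambda(q))\cong R\Gamma(X,j_!Q(q))[-1].
\end{equation}

\begin{lemma}\label{rankone}
Let $F$ be a motive and $W$ an analytic test ring. Put $\mathfrak p=\bigcap_m\pi^mW$ and $\mathfrak q=\sqrt{\pi W}$, so that $W_1=(W/\mathfrak p)_{\mathfrak q}$ is an analytic test ring of rank one. Then $F^\sharp(S)\to F^\sharp(S\otimes_WW_1)$ is an isomorphism for every $W$-scheme $S$.
\end{lemma}
\begin{proof}
We first show that $F(B)\cong F(L)$ for a test ring $B$ over $K$ with residue field $L$. Since $B$ is henselian and $B=B^{\pf}$, the field $L$ lifts to a subfield of $B$ containing $K$. Then $B$ is a filtered colimit of henselisations of smooth $L$-schemes at rational points. On such a henselisation, a homotopy invariant presheaf with transfers killed by $n$ has the same value as on $L$, by the rigidity theorem (\cite[Thm. 4.4]{SV}, \cite{HY}). This proves the assertion. It follows that $F(B)\cong F(B/\mathfrak r)$ for every prime $\mathfrak r$.

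Both sides of the map in the lemma are objects of $\Sh(W)$. So we may assume that $S=\Spec W'$ for a test ring $W'$, and that $W'$ is analytic, since otherwise both sides vanish. The reduction $W''$ of $W'\otimes_WW_1$ is the localisation of $W'/\sqrt{\mathfrak pW'}$ at the image of $W\setminus\mathfrak q$. As $\mathfrak pW'$ lies in the prime ideal $\bigcap_m\pi^mW'$, the element $\pi$ is a non-zero non-unit of $W'/\sqrt{\mathfrak pW'}$. For $s\in W\setminus\mathfrak q$ we have $s^2\mid\pi$, so $\pi$ does not divide $s$ in this ring. Hence $W''$ is analytic, and $W''_K$ is the quotient of $W'_K$ by a prime ideal. The first paragraph applies.
\end{proof}

A \emph{model} of a smooth projective $K$-scheme is a flat projective $V$-scheme with that generic fibre. Models exist and are finitely presented, and every morphism extends to suitable models.

\begin{lemma}\label{fubini}
Let $F$ be a motive and let $\mathcal Y$ be a model of $Y$. Assume that $R\Gamma(\mathcal Y_W,j_!F)=0$ for all analytic test rings $W$ of rank one. Then the natural maps
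$$j_!(F^Y)\to(j_!F)^{\mathcal Y}\qquad\text{and}\qquad (F^Y)^\sharp\to(F^\sharp)^{\mathcal Y}$$
are isomorphisms.
\end{lemma}
\begin{proof}
Since $j_*(F^Y)=(j_*F)^{\mathcal Y}$, it suffices to treat the second map. We check it on an analytic test ring $W$. Lemma \ref{rankone}, applied to the motives $F^Y$ and $F$, allows us to assume that $W$ has rank one. The fibre of the map is then $R\Gamma(\mathcal Y_W,j_!F)=0$.
\end{proof}

Theorem \ref{mt} will be deduced from the following comparison between algebraic and analytic motivic cohomology.

\begin{proposition}\label{gaga}
Let $X$ be proper and finitely presented over $V$, and let $q\geq\dim X_K$. Then $R\Gamma(X_K,\Lambda(q))\to R\Gamma(X,\Lambda(q)^\sharp)$ is an isomorphism. Equivalently, $R\Gamma(X,j_!\Lambda(q))=0$.
\end{proposition}

To state the key lemma, let $\Sh(V)^\sharp\subset\Sh(V)$ consist of the sheaves which vanish on all schemes on which $\pi$ is invertible or zero. The inclusion has a left adjoint: one restricts a sheaf to these schemes, extends by zero and takes the cofibre of the counit. This adjoint does not change the values on analytic test rings, and it sends $j_*F$ to $F^\sharp$. Thus $\Sh(V)^\sharp$ is a symmetric monoidal localisation of $\Sh(V)$, in which isomorphisms are detected on analytic test rings. Checking on these rings, we find:
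\begin{itemize}
\item The functor $\sharp:\Sh(K)\to\Sh(V)^\sharp$ is symmetric monoidal.
\item If $X$ is proper and finitely presented, then $X(W)=X(W_K)$. Hence $\Lambda[X_K]^\sharp$ is the image of $\Lambda[X]$.
\item Let $c=n^2\pi$ and let $\sigma$ be the endomorphism $t\mapsto ct$ of $\A^1_V$. Then $W_K=\bigcup_mc^{-m}W$. Hence $\Lambda[\A^1_K]^\sharp$ is the image of the colimit of $\Lambda[\A^1_V]$ along $\sigma$.
\end{itemize}
We call $G\in\Sh(V)^\sharp$ \emph{$\A^1$-local} if $G\to\uHom(\Lambda[\A^1_K]^\sharp,G)$ is an isomorphism. By the last point, this means that $G(S)\cong R\varprojlim_\sigma G(\A^1_S)$ for all finitely presented $S$.

Let $\mathbf H^\sharp$ be the category of $\A^1$-local objects, and let $\mathbf H$ be the category of $\A^1$-invariant objects of $\Sh(K)$. Analytification followed by $\A^1$-localisation induces a symmetric monoidal functor $u:\mathbf H\to\mathbf H^\sharp$ which preserves colimits.

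\begin{keylemma}\label{key}
Let $F\in\DM$.
\begin{itemize}
\item[(a)] The sheaf $F^\sharp$ is $\A^1$-local. In other words, $uF=F^\sharp$.
\item[(b)] We have $R\Gamma(\P^1_V,j_!(F(1)))=0$.
\end{itemize}
\end{keylemma}

\begin{proof}[Proof of proposition \ref{gaga}]
Let $\mathbb T\in\mathbf H$ be the reduced part of $\Lambda[\P^1_K]$. The cyclic permutation of $\mathbb T^{\otimes 3}$ is homotopic to the identity. By \cite[Cor. 2.22]{Ro}, the categories of $\Omega$-spectra in $\mathbf H$ and $\mathbf H^\sharp$, with respect to $\mathbb T$ and $u\mathbb T$, are therefore the symmetric monoidal categories obtained by inverting these objects. So $u$ extends to a symmetric monoidal functor between them. It sends an $\Omega$-spectrum $(F_m)_{m\geq0}$ to the $\Omega$-spectrum associated with the prespectrum $(uF_m)_{m\geq0}$.

Call an $\Omega$-spectrum $\mathbf F=(F_m)$ \emph{good} if each $F_m$ is a motive and, for $m\geq1$, is the Tate twist of an effective motive. In this case $uF_m=F_m^\sharp$ by (a). By (b), applied over all analytic test rings of rank one, and by lemma \ref{fubini} for $\P^1$, we have
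$$F_m^\sharp\cong\uHom(\mathbb T,F_{m+1})^\sharp\cong\uHom(u\mathbb T,F_{m+1}^\sharp).$$
So $(F_m^\sharp)$ is already an $\Omega$-spectrum, and $\Omega^\infty u\mathbf F=F_0^\sharp$.

Put $Z=X_K$ and $\mathbf F=(\Lambda(q+m)[2m])_m$. This is a good $\Omega$-spectrum. We claim that
$$\mathbf F^Z=\uHom(\Sigma^\infty\Lambda[Z],\mathbf F)=(\Lambda(q+m)^Z[2m])_m$$
is good as well. Let $f:Z\to\Spec K$ be the structure map. We use the six operations for $H\Lambda$-modules, and the equivalence of $H\Lambda$-modules over $K$ with non-effective motives \cite{CD}. Stratify $Z_{\mathrm{red}}$ by smooth connected schemes $U$. Localisation and purity show that $F'=f_*f^*H\Lambda(q)=f_!f^*H\Lambda(q)$ is a finite extension of the motives $M(U)(q-\dim U)[-2\dim U]$. Since $q\geq\dim Z$, it is effective. By smooth base change $\Lambda(q+m)^Z=F'(m)$, which proves the claim.

Next, $\Sigma^\infty\Lambda[Z]$ is dualisable. Indeed, $\mathbf H$ is generated by the compact objects $\Lambda[U]$ with $U$ smooth, so the compact object $\Lambda[Z]$ lies in the thick subcategory they generate. Each $\Sigma^\infty\Lambda[U]$ is dualisable, because $\Sigma^\infty U_+$ is dualisable in the stable motivic homotopy category of $K$ once the exponential characteristic is inverted \cite[App. B]{LYZ}.

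As $u$ is symmetric monoidal, we obtain
$$u(\mathbf F^Z)\cong\uHom(u\Sigma^\infty\Lambda[Z],u\mathbf F).$$
Apply $\Omega^\infty$ and evaluate on $V$. Since both $\mathbf F^Z$ and $\mathbf F$ are good, we find that the natural map
$$R\Gamma(Z,\Lambda(q))=R\Gamma(V,(\Lambda(q)^Z)^\sharp)\to R\Gamma(X,\Lambda(q)^\sharp)$$
is an isomorphism.
\end{proof}

We now turn to the key lemma, starting in relative dimension one. From here on $C$ denotes a smooth projective curve over $K$, not necessarily geometrically connected, and $\C$ denotes a model of $C$.

\begin{claim}\label{curves}
We have $R\Gamma(\C,j_!\Lambda(1))=0$. The group $H^2(\C,j_!\Lambda)$ is naturally the group of classes in $H^1_{\et}(C,\Lambda)$ which vanish on $W_K$ for every analytic test ring $W$ over $\C$.
\end{claim}
\begin{proof}
The second assertion follows from (\ref{shift}) and (\ref{lowest}) for $q=0$.

The complex $R\Gamma(\C,j_!\Lambda(1))$ lies in degrees $\leq3$ by (S2), and in degrees $\geq 3$ by (\ref{shift}). By (\ref{lowest}) its $H^3$ consists of the classes $\alpha\in H^2(C,Q(1))=\Br(C)[n]$ which vanish on all $W_K$. Let $\alpha$ be such a class, represented by an Azumaya algebra $\mathcal B$.

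Let $\hat K$ be the completion of $K$, and let $C^{an}$ be the Berkovich space of $C_{\hat K}$. Its local rings are henselian, and their residue fields $\kappa(x)$ are henselian valued fields of rank one \cite[Thms. 2.1.5, 2.3.3]{Be}. The valuation ring of $\kappa(x)^{\pf}$ is an analytic test ring over $\C$. Since $n$ is invertible in $K$, the class $\alpha$ vanishes on $\kappa(x)$, and hence on the local ring at $x$.

So $\mathcal B^{an}$ is locally a matrix algebra on the topological space $C^{an}$. The obstruction to writing it as the endomorphism algebra of a vector bundle lies in $H^2(C^{an},\O^\times)$. This group is zero, because the space has cohomological dimension at most one \cite[Prop. 1.2.18]{Be}. By GAGA, $\alpha$ vanishes on $C_{\hat K}$.

It therefore vanishes on $C\times U$ for some smooth $K$-scheme $U$ with a $\hat K$-point. As $K$ is henselian, $U$ has a $K$-point, and $\alpha=0$.
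\end{proof}

Thus lemma \ref{fubini} applies to $F=\Lambda(1)$ and any curve. The next claim will let us pass from motives of curves to arbitrary motives. Let $\mathcal D\subset\DM$ be the thick subcategory generated by the $M(C)$, and let $\mathcal D^\perp$ be its right orthogonal.

\begin{claim}\label{generation}
Let $S$ be $\A^1_V$ or $\P^1_V$ and let $F\in\DM$. There is a map $G\to F$ in $\DM$ such that $H^*(S,j_!G)\to H^*(S,j_!F)$ is surjective, and $G$ has a filtration with six graded pieces, each a direct sum of shifts of motives $M(C)$. If $F\in\mathcal D^\perp$, then $R\Gamma(S,j_!F)=0$.
\end{claim}
\begin{proof}
Put $F_0=F$. Choose inductively a direct sum $G_i$ of shifts of motives $M(C)$ and a map $G_i\to F_i$ which is surjective on $H^*(C,-)$ for all $C$. Let $F_{i+1}$ be its cofibre, and let $G$ be the fibre of $F_0\to F_6$. If $F\in\mathcal D^\perp$ we can take all $G_i$ to be zero. It remains to show that $F_0\to F_6$ is zero on $H^*(S,j_!-)$.

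The map $F_i\to F_{i+1}$ is zero on $H^*(C,-)$. For an open subset $U=C\setminus Z$ with $Z$ finite, $M(U)$ is an extension of $M(C)$ by $M(Z)(1)[1]$, and the latter is a summand of $M(\P^1_Z)[-1]$. So $F_i\to F_{i+2}$ is zero on the cohomology of all smooth $K$-schemes of dimension $\leq1$. Hence it is zero on the cohomology of all test rings of transcendence degree $\leq 1$ over $K$.

Let $\mathcal F$ be the image of $\cH^bF_i\to\cH^bF_{i+2}$. Every test ring over a $K$-scheme of finite type and dimension $\leq1$ factors through one of transcendence degree $\leq 1$, so $\mathcal F$ has no sections on such schemes. Since $j_!\mathcal F\subset j_*\mathcal F$, the sheaf $j_!\mathcal F$ has no sections on finitely presented $V$-schemes $S'$ with $\dim S'_K\leq1$.

Every cdh covering of such an $S'$ has a refinement which is quasi-finite on generic fibres. It suffices to check this for the two kinds of generating coverings, and it is clear for Nisnevich coverings. For a proper covering $P\to S'$, choose a closed subscheme of $P_K$ which is finite and completely decomposed over $S'_K$. Its closure in $P$, together with $P\otimes V/\pi$, gives the refinement.

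The fibre products formed from these refinements again have generic fibres of dimension $\leq 1$. Cartan's criterion \cite[Tag 03F9]{St} now gives $H^*_{\cdh}(S,j_!\mathcal F)=0$. So $F_i\to F_{i+2}$ is zero on the $E_2$-terms of (S2) for $j_!$. As $\dim_vS\leq2$, the composite of three such maps is zero on $H^*(S,j_!-)$.
\end{proof}

\begin{proof}[Proof of key lemma \ref{key}(a)]
Let $NF(S)$ be the fibre of the restriction $F^\sharp(\A^1_S)\to F^\sharp(S)$ along the zero section. We have to show that $R\varprojlim_\sigma NF(S)=0$ for finitely presented $S$. By (S2), it suffices to find an $e$ such that $\sigma^e$ is zero on $H^*(W,NF)$ for all analytic test rings $W$. By lemma \ref{rankone} we may assume that $W$ has rank one. The exponents found below do not depend on $V$, so in each step it is enough to treat $W=V$.

\emph{Step 1: $e=1$ works for $F=E(1)$.} Let $\bar V$ be the valuation ring of an algebraic closure $\bar K$, let $\mathbb K$ be the completion of $\bar K$, and put $R=\bar V[t]^h[1/\pi]$. By lemma \ref{etale}, $NF(V)$ is the Galois cohomology of the fibre of
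$$R\Gamma_{\et}(R,\mu_n)\to R\Gamma_{\et}(\bar K,\mu_n).$$
The ring $R$ is a colimit of coordinate rings of affine curves over $\bar K$, so it has no cohomology in degrees $\geq2$. By the theorem of Fujiwara--Gabber \cite[Thm. 6.11]{BM}, it has the same \'etale cohomology as the Tate algebra $\mathbb K\langle t\rangle$, which is a principal ideal domain. So the fibre is concentrated in degree one. There it is the group of units $g\in\mathbb K\langle t\rangle$ with $g(0)=1$, modulo $n$-th powers.

Such a unit lies in $1+t\O_{\mathbb K}\langle t\rangle$, so $g(ct)=1+n^2\pi h$ with $h\in t\O_{\mathbb K}\langle t\rangle$. The equation $(1+ny)^n=1+n^2\pi h$ reads
$$y+\tbinom n2y^2+\dots+n^{n-2}y^n=\pi h,$$
and it has a solution by Hensel's lemma. Hence $\sigma$ is zero on this Galois module, and therefore on its cohomology.

\emph{Step 2: $e=1$ works for $F=\Lambda(1)$.} The complex $R\Gamma(\A^1_V,j_!F)$ lies in degrees $\leq3$ by (S2), and $F(\A^1_K)$ lies in degrees $\leq1$. So $NF(V)$ lies in degrees $\leq2$. In these degrees its cohomology injects into that of step 1, because $Q(1)^\sharp$ lies in degrees $\geq2$.

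\emph{Step 3: $e=3$ works for $F=M(C)$.} Poincar\'e duality gives $M(C)=\Lambda(1)^C[2]$. By lemma \ref{fubini} we get $NF(V)=R\Gamma(\C,N(\Lambda(1)))[2]$. Now use step 2 and (S2) on $\C$.

\emph{Step 4: $e=18$ works for every $F$.} We have $F(\A^1_K)=F(K)$ and $j_!F(V)=0$. Hence $NF(V)=R\Gamma(\A^1_V,j_!F)[1]$. Let $G\to F$ be as in claim \ref{generation}. By step 3, $\sigma^{18}$ is zero on $H^*(V,NG)$, and this group surjects onto $H^*(V,NF)$.
\end{proof}

For part (b), consider the functor $\Phi(F)=R\Gamma(\P^1_V,j_!F)$ on $\DM$. Its restriction to $\mathcal D$ is an exact functor to spectra, hence a filtered colimit of functors $\map(P_i,-)$ with $P_i\in\mathcal D$. By Yoneda's lemma we get a natural transformation
$$\colim_i\map(P_i,F)\to\Phi(F)$$
on all of $\DM$. Both sides preserve colimits, so it is an isomorphism on the localising subcategory generated by $\mathcal D$. Both sides vanish on $\mathcal D^\perp$, by claim \ref{generation}. So it is an isomorphism for all $F$.

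The functor $P\mapsto P^*=\uHom(P,\Lambda(1)[2])$ preserves $\mathcal D$. By Poincar\'e duality for curves and cancellation, $\uHom(P,F(1)[2])=P^*\otimes F$ for $P\in\mathcal D$ and $F\in\DM$. Put $T=\colim_iP_i^*$. For $F\in\DM$ and $Y$ smooth over $K$ we obtain natural isomorphisms
\begin{equation}\label{T}
\Phi(F(1)[2])=(T\otimes F)(K),\qquad T(Y)=\Phi(\Lambda(1)^Y[2]).
\end{equation}

\begin{claim}\label{degree}
For every smooth $Y$, the complex $T(Y)$ is concentrated in degree $2$.
\end{claim}
\begin{proof}
On smooth schemes $H^i(-,\Lambda(1))=0$ for $i>2$. So the motive $\Lambda(1)^Y[2]$ lies in degrees $\leq0$, and $T(Y)$ lies in degrees $\leq2$ by (S2).

By smooth base change, $E(1)^Y$ is \'etale cohomology with coefficients in the complex of Galois modules $R\Gamma_{\et}(Y_{\bar K},\mu_n)$. Lemma \ref{etale} therefore gives $T(Y)=\Phi(Q(1)^Y)[1]$. The complex $\Phi(Q(1)^Y)$ lies in degrees $\geq2$. By (\ref{lowest}), its $H^2$ is a subgroup of $\Br(\P^1\times Y)[n]=\Br(Y)[n]$ whose elements vanish along the section $0\in\P^1(V)$. So this $H^2$ is zero, and $T(Y)$ lies in degrees $\geq2$.
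\end{proof}

Thus $\T=T[2]$ is a homotopy invariant sheaf with transfers which has no higher cohomology on smooth schemes.

\begin{claim}\label{vanishing}
We have $\T(W_K)=0$ for every analytic test ring $W$.
\end{claim}
\begin{proof}
We use two facts from \cite[Sec. 2]{KaS}. A homotopy invariant Nisnevich sheaf with transfers is birational if its contraction vanishes. A birational presheaf with transfers is a homotopy invariant Nisnevich sheaf without higher cohomology.

The contraction $\T_{-1}(Y)$ is a summand of $H^1(\P^1\times Y,\T)=0$, so $\T$ is birational. A section $\xi\in\T(C)$ defines a map $\xi_*$ to $\T$ from the birational sheaf $\cH^0M(C)$, whose value on a connected $Y$ is $CH_0(C_{K(Y)})/n$. Let $\T'$ be the presheaf cokernel of the sum of all the maps $\xi_*$. It is birational and vanishes on all $C$, so it lies in $\mathcal D^\perp$. Since $T$ is a colimit of objects of $\mathcal D$, the surjection $\T\to\T'$ is zero. Hence $\T'=0$.

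By lemma \ref{rankone} we may assume that $L=W_K$ is a field. It remains to show that each map $\xi_*:CH_0(C_L)/n\to\T(L)$ is zero. We apply lemma \ref{fubini} twice, first for $C$ and then for $\P^1$, and use $\Lambda(1)^{\P^1}=\Lambda(1)\oplus\Lambda[-2]$ and claim \ref{curves}. This gives
$$T(C)=R\Gamma(\P^1_V\times\C,j_!\Lambda(1))[2]=R\Gamma(\C,j_!(\Lambda(1)^{\P^1}))[2]=R\Gamma(\C,j_!\Lambda),$$
naturally in $\C$. By claim \ref{curves}, $\xi$ therefore corresponds to a $\Lambda$-torsor $g:\tilde C\to C$ which is trivial at all analytic test rings over $\C$. By naturality $g^*\xi=0$, so $\xi_*\circ g_*=0$.

If $x$ is a closed point of $C_L$, then the valuation ring of $L(x)$ is an analytic test ring over $\C$. So $x$ lifts to an $L(x)$-point of $\tilde C$. Hence $g_*:CH_0(\tilde C_L)\to CH_0(C_L)$ is surjective, and $\xi_*=0$ on $L$.
\end{proof}

\begin{proof}[Proof of key lemma \ref{key}(b)]
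By (\ref{T}) we have to show that $(\T\otimes F)(K)=0$. We may assume that $F=M(Y)$ with $Y$ smooth and affine.

Let $W$ be an analytic test ring with quotient field $L$. For a closed point $y$ of an $L$-scheme of finite type, let $W^y$ be the integral closure of $W$ in $L(y)$. It is again an analytic test ring. Call a closed point $y$ of $Y_L$ \emph{integral} if it extends to a $W^y_K$-point of $Y$. We claim that for every complex $P$ of presheaves with transfers
\begin{equation}\label{tensor}
(P\otimes^L\Lambda_{\tr}(Y))(W_K)\cong\bigoplus_{y\text{ integral}}P(W^y_K),
\end{equation}
where the tensor product is that of presheaves with transfers.

Both sides preserve colimits. So it is enough to give an isomorphism for $P=\Lambda_{\tr}(U)$, with $U$ smooth and separated, which is natural for finite correspondences. As $W_K$ is a union of smooth subalgebras, $\Lambda_{\tr}(U)(W_K)$ is free on the closed points of $U_L$ whose closure is finite over $W_K$. These are the integral points. An integral point of $(U\times Y)_L$ is the same as an integral point $y$ of $Y_L$ together with a closed point of $U_{L(y)}$ which is integral with respect to $W^y$. The resulting isomorphism is given by the push-forward of zero-cycles along the maps $U_{L(y)}\to(U\times Y)_L$, and this commutes with correspondences in $U$. This proves (\ref{tensor}).

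Let $G$ be the sheaf generated by $\T\otimes^L\Lambda_{\tr}(Y)$. By (\ref{tensor}) and claim \ref{vanishing} we have $G^\sharp=0$. The motive $\T\otimes F$ is the Nisnevich sheafification of the Suslin complex of $\T\otimes^L\Lambda_{\tr}(Y)$. So it is the $\A^1$-localisation of $G$ in $\Sh(K)$, and $u(\T\otimes F)=0$. By part (a) this says that $(\T\otimes F)^\sharp=0$. Evaluating on $V$ gives $(\T\otimes F)(K)=0$.
\end{proof}

We return to the notation of the introduction.

\begin{proof}[Proof of theorem \ref{mt}]
On all $\O_K$-schemes, let $Q(q)$ be the cdh sheafification of the presheaf $\tau^{>q}R\Gamma_{\et}(-,\Lambda(q))$. It is finitary \cite[Sec. 8.4]{BL}, and on $K$-schemes it is the sheaf used above. By \cite[Sec. 5]{Bo} there is a natural triangle
\begin{equation}\label{bouis}
R\Gamma(S,\Lambda(q))\to R\Gamma_{\et}(S,\Lambda(q))\to R\Gamma(S,Q(q)).
\end{equation}
For a henselian local ring $B$ with residue field $\kappa$ we have
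\begin{equation}\label{rigid}
\tau^{>q}R\Gamma_{\et}(B,\Lambda(q))\cong\tau^{>q}R\Gamma_{\et}(\kappa,\Lambda(q)).
\end{equation}
This is classical at the primes invertible in $\kappa$, and it is \cite[Thm. 5.2]{AMMN} at the characteristic of $\kappa$.

Let $G(S)$ be the fibre of $R\Gamma(S,Q(q))\to R\Gamma(S\otimes k,Q(q))$. This is a finitary cdh sheaf. It agrees with $Q(q)$ on $K$-schemes. By (\ref{rigid}) and nil-invariance, it vanishes on henselian valuation rings in which $\pi$ is not a unit. Hence $G=j_!Q(q)$.

If $\ch K>0$, then $G(S)=G(S^{\pf})$, as one sees on henselian valuation rings. So to compute $G(X)$ we may replace $\O_K$ by $V=\O_K^{\pf}$. Now (\ref{shift}) and proposition \ref{gaga} give $G(X)=0$. By (\ref{bouis}) this proves (1).

Since $Q(q)$ is nil-invariant, it takes the same value on $X$ and on all $X_m$. By (\ref{bouis}) it therefore suffices to prove (2) for $H^i_{\et}$, and we may assume that $n$ is a prime power. If $n$ is invertible in $k$, this is proper base change.

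Otherwise $\O_K$ has mixed characteristic and $n=p^r$ with $p=\ch k$. Write $\hat H(S)$ for the syntomic cohomology modulo $p^r$, in weight $q$, of the $p$-adic completion of $S$. The fibre of $R\Gamma_{\et}(X,\Lambda(q))\to\hat H(X)$ is the \'etale cohomology of $X$ with coefficients in the extension by zero of $\mu_n^{\otimes q}$ \cite[Sec. 8.4]{BL}. It vanishes by proper base change. The functor $\hat H$ is finitary, and $\hat H(S)\cong R\varprojlim_m\hat H(S_m)$ whenever $S$ has bounded $p$-power torsion \cite[Sec. 7.4]{BL}.

Let $D_m$ be the fibre of $\hat H(X)\to\hat H(X_m)$. Apply the last statement to the product $S$ of $X$ with the profinite set $\mathbb N\cup\{\infty\}$. As $\hat H$ is finitary, we get $R\varprojlim_m\bigoplus_{\mathbb N}D_m=0$. So $\varprojlim_m H^i(D_m)=0$ and $\varprojlim^1_m\bigoplus_{\mathbb N}H^i(D_m)=0$. By \cite{Em}, the second condition is equivalent to the Mittag-Leffler condition for $\{H^i(D_m)\}_m$. Hence this system is pro-zero for every $i$, which proves (2).
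\end{proof}

\begin{proof}[Proof of corollary \ref{integral}]
With finite coefficients the sequence is the Mayer--Vietoris sequence of the square in theorem \ref{mt}. Now form the same square with $\Z(q)$ and its \'etale sheafification. Its total fibre has torsion cohomology, since motivic and \'etale motivic cohomology agree rationally \cite[Prop. 3.6]{Ge1}. By the theorem it vanishes modulo every $n$. So it is zero.
\end{proof}

\begin{proof}[Proof of corollary \ref{milnor}]
Let $n=p^r$ and let $B$ be a henselian local ring of $X_m$. For $B_{\mathrm{red}}$, which is ind-smooth over $k$, motivic cohomology is $\tau^{\leq d}R\Gamma_{\et}(-,\Lambda(d))$ \cite[Thm. B]{BoK}. By (\ref{bouis}), (\ref{rigid}) and the nil-invariance of $Q(d)$, the same holds for $B$. By \cite[Thm. 3.1]{LM}, the group $H^d_{\et}(B,\Lambda(d))$ is the improved Milnor K-group of $B$ in degree $d$, modulo $p^r$. As $X_m$ has Nisnevich cohomological dimension at most $d$, we get
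$$H^{2d}(X_m,\Lambda(d))=H^d_{\Nis}(X_m,\mathcal K^M_d/p^r).$$
Since $H^{2d}(X,\Lambda(d))=CH^d(X)/p^r$, the corollary is the case $(i,q)=(2d,d)$ of theorem \ref{mt}(2).
\end{proof}

\section{Remarks on the cycle class map}\label{remarks}
By theorem \ref{mt}(1), the cycle class maps of $X$ and of $X_0$ have the same cone in weights $\geq d$. Results over the residue field can therefore be transported to $X$, including their $p$-primary parts.

\begin{corollary}\label{cycle}
Let $\ch K=0$, let $X$ be smooth and projective over $\O_K$ and let $n$ be arbitrary. The cycle class map
$$CH^q(X,a;\Lambda)\to H^{2q-a}_{\et}(X,\Lambda(q))$$
is bijective in each of the following cases:
\begin{enumerate}
\item $k$ is algebraically closed and $q\geq d$;
\item $k$ is finite and $q>d$;
\item $k$ is finite, $q=d$ and $0\leq a\leq2$.
\end{enumerate}
\end{corollary}
\begin{proof}
The cone is $R\Gamma(X_0,Q(q))$. In case (1) it vanishes by \cite[Thm. 3.1]{Ge2}, which says that cycle complexes of dimension $\leq 0$ over an algebraically closed field satisfy \'etale descent.

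In case (2), the residue fields of $X_0$ have cohomological dimension at most $d+1$ at primes $\ell\neq p$, and they have no non-zero differential forms of degree $q$. So the cone vanishes by (\ref{rigid}).

In case (3), $H^i(X_0,Q(d))$ is the Kato homology group $KH_{2d+1-i}(X_0,\Lambda)$. The groups that matter are $KH_{a+1}$ and $KH_{a+2}$. By \cite{JS} and the norm residue theorem, $KH_b(X_0,\Lambda)=0$ for $1\leq b\leq4$.
\end{proof}

The link between (\ref{res}) and torsion zero-cycles is explained in \cite[Sec. 3]{Lu1}, where it depends on the conjectural injectivity of $res$ and on $p\nmid n$. Neither assumption is needed any more.

\begin{corollary}
Let $K$ be a finite extension of $\mathbb Q_p$, let $X$ be smooth and projective over $\O_K$ and let $n$ be arbitrary. Then $CH^d(X,1;\Lambda)$ is finite. If $CH_1(X_0)/n$ is finite, then so is $CH_0(X_K)[n]$.
\end{corollary}
\begin{proof}
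The groups $H^i_{\et}(X,\Lambda(d))$ are finite; for the $p$-primary part see \cite[Sec. 10]{Sa}. So the first assertion follows from corollary \ref{cycle}(3). In the localisation sequence
$$CH^d(X,1;\Lambda)\to CH^d(X_K,1;\Lambda)\to CH_1(X_0)/n$$
the middle group surjects onto $CH_0(X_K)[n]$. This gives the second assertion.
\end{proof}

\begin{remark}\label{sharp}
The thickenings in theorem \ref{mt}(2) cannot be omitted. Let $p$ be odd, let $n=p$, and let $X$ be an elliptic curve over $W(\bar{\mathbb F}_p)$ with ordinary reduction whose Serre--Tate parameter is not a $p$-th power. Then $\Pic(X)[p]=0$. So the source of (\ref{res}) is $\O_K^\times/p\neq0$, its target is $\Pic(X_0)[p]=\Z/p\Z$, and the map is zero.

The bound $q\geq d$ cannot be lowered either. Let $Y$ be the square of an elliptic curve over $\Z_p$ whose generic fibre has no complex multiplication. The Picard number of $Y_0$ exceeds that of $Y_K$, so $\Pic(Y)/\ell\to\Pic(Y_0)/\ell$ is not surjective for large primes $\ell$. By the projective bundle formula, the theorem fails for $Y\times\P^{d-2}$ in weight $d-1$, for every $d\geq2$.
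\end{remark}

\begin{remark}
It is natural to ask whether theorem \ref{mt}(1) also holds when $K$ has characteristic $p$ and $p$ divides $n$. We do not know this. Our argument breaks down in two places: motives modulo $p$ are then not rigid, so lemma \ref{rankone} fails, and a unit on a disc need not become a $p$-th power on any smaller disc, so step 1 in the proof of key lemma \ref{key}(a) fails.
\end{remark}

\end{document}
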